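\documentclass{amsproc}
\usepackage{amssymb}
\usepackage{mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}

\begin{document}

\title[Axisymmetric flows with Type I swirl]{Quantitative bounds for axisymmetric Navier-Stokes flows with Type I swirl}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An axisymmetric solution of the three-dimensional Navier-Stokes equations cannot blow up at time $T_*$ if its velocity is $O((T_*-t)^{-1/2})$. We show that it is enough to impose this bound, with an arbitrarily large constant, on the swirl component $u_\theta$ alone. The result is quantitative: at a singularity, $(T_*-t)^{1/2}\|u_\theta(t)\|_{L^\infty}$ must exceed a power of $\log\log\log\log\frac{1}{T_*-t}$ along a sequence of times. We also rule out Type I behaviour of the swirl in $L^q$ for every $q>3$. The main step is to show that most of the vorticity created by the swirl cannot travel far along the axis.
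\end{abstract}

\maketitle

\section{Introduction}

We study the Navier-Stokes equations
\begin{equation}\label{ns}
\begin{split}
\partial_t u+(u\cdot\nabla)u&=\Delta u-\nabla p\\
\nabla\cdot u&=0
\end{split}
\end{equation}
on $\R^3$. All solutions below are \emph{classical} in the sense of \cite{tao}: they are smooth, and every derivative lies in $L^\infty_tL^2_x$ on compact time intervals. We take Schwartz initial data, and write $T_*$ for the maximal time of existence.

The equations are invariant under the rescaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$, and a basic question is which scale-invariant bounds prevent blowup. Escauriaza, Seregin and \v{S}ver\'ak \cite{ess} showed that a bound in $L^\infty_tL^3_x$ does so. Tao \cite{tao} made this quantitative with a triple exponential estimate, which Liu and Meng \cite{lm} have recently improved to a double exponential. These proofs use the fact that a bounded $L^3$ norm cannot have a substantial share at every scale. They therefore do not reach the \emph{Type I} bound $|u|\lesssim(T_*-t)^{-1/2}$, which permits the same behaviour at every scale. Whether Type I blowup can occur is open.

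More is known for \emph{axisymmetric} solutions $u=u_re_r+u_\theta e_\theta+u_ze_z$, whose components in cylindrical coordinates $(r,\theta,z)$ do not depend on $\theta$. If the \emph{swirl} $u_\theta$ vanishes, the solution is global \cite{lady}, \cite{uy}. In general one has the a priori bound $|u_\theta|\lesssim 1/r$, together with the following theorem.

\begin{theorem}[No Type I blowup]\label{old} \cite{csty}, \cite{knss}, \cite{ss}
If a classical axisymmetric solution has $T_*<\infty$, then
$$\limsup_{t\to T_*^-}\,(T_*-t)^{1/2}\|u(t)\|_{L^\infty(\R^3)}=+\infty.$$
\end{theorem}

Quantitative estimates in this class, under critical bounds on the whole velocity, were obtained in \cite{palasek}, \cite{op}. Zhang \cite{zhang} weakened the Type I condition to a bound on the inward radial velocity.

Since the swirl is the only obstruction to global regularity, and the only component with a critical a priori bound, one would like criteria that involve $u_\theta$ alone. The Prodi-Serrin conditions need only be imposed on $u_\theta$ \cite{np}, \cite{cfz}, and it also suffices for $ru_\theta$ to have a logarithmic modulus of continuity at the axis \cite{lz}, \cite{wei}. These criteria make the swirl small at small scales, so that it can be absorbed in an energy estimate. Under the bound $|u_\theta|\le A(T_*-t)^{-1/2}$, the same energy estimate permits growth like $(T_*-t)^{-O(A^2)}$, which is of use only for small $A$. In this paper we treat arbitrary $A$. It is convenient to start the solution at time $-1$ and to put the potential singularity at time $0$.

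\begin{theorem}[Quantitative regularity from the swirl]\label{main-1}
Let $-1<t_*<0$ and $A\ge2$. Let $u:[-1,t_*]\times\R^3\to\R^3$ be a classical axisymmetric solution to \eqref{ns} whose initial data obey
\begin{equation}\label{data}
|\nabla^ju(-1,x)|\le A(1+|x|)^{-5}\quad\text{for }j=0,1,2.
\end{equation}
Suppose that
\begin{equation}\label{type1}
|u_\theta(t,x)|\le A|t|^{-1/2}
\end{equation}
on $[-1,t_*]\times\R^3$. Then, on the same region,
$$|u(t,x)|\le\exp\exp\exp\exp(A^{O(1)}).$$
In particular the bound is independent of $t_*$.
\end{theorem}

\begin{theorem}[Quantitative blowup criterion]\label{main-2}
There is an absolute constant $c>0$ such that every classical axisymmetric solution with $T_*<\infty$ satisfies
$$\limsup_{t\to T_*^-}\frac{(T_*-t)^{1/2}\|u_\theta(t)\|_{L^\infty(\R^3)}}{(\log\log\log\log\frac1{T_*-t})^c}=+\infty.$$
\end{theorem}

\begin{theorem}[No Type I swirl in $L^q$]\label{main-3}
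Let $3<q\le\infty$. Every classical axisymmetric solution with $T_*<\infty$ satisfies
$$\limsup_{t\to T_*^-}\,(T_*-t)^{\frac12-\frac3{2q}}\|u_\theta(t)\|_{L^q(\R^3)}=+\infty.$$
\end{theorem}

Note that the a priori bound $|u_\theta|\lesssim1/r$ already gives a Type I bound on the swirl outside any tube $\{r\le\eta(T_*-t)^{1/2}\}$. So Theorem \ref{main-2} says that a singularity must concentrate swirl in a tube much thinner than the parabolic scale.

We now describe the proof informally. The goal is to pass from \eqref{type1} to a Type I bound on the whole velocity (Theorem \ref{main-est}), after which a comparison argument finishes the job. The quantity $\Omega=\omega_\theta/r$ is transported and diffused, and the swirl acts on it as a source concentrated near the axis. Divide time into \emph{generations} $|t|\sim4^{-k}$, and rescale each to unit size. The norm $\|\Omega\|_{L^{5/4}}$ is subcritical, so the vorticity made in one generation fades geometrically in later ones.

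The difficulty is that \eqref{type1} only bounds the source per unit length of the axis, and the axis is infinitely long. We therefore measure the \emph{density} of $|\Omega|^{5/4}$ in slabs $\{|z-z_1|\le Z\}$ of a large width $Z$. A density of size $K$ produces a source of density $O(A^{5/2}K^{4/5})$, which is sublinear in $K$. But transport can raise the density. A pair of thin vortex rings of radius $Z$, holding all the vorticity of one slab, moves at a speed comparable to $Z$, and so can carry vorticity from slab to slab. Because of this, a worst-case estimate on the transport loses a factor $\exp(O(K))$, however large $Z$ is, and the bootstrap fails to close.

We remove this loss by showing that the worst case is rare. The velocity at distance $d\ge Z^{1/2}$ from a point $z_0$ of the axis is at most $d$ times a power of a maximal function of the density at $z_0$. For vorticity created at $z_0$ to travel a distance $Z$, the time integral of this quantity must be $\gtrsim\log Z$. By the maximal inequality, this happens only for a proportion $O(K/\log Z)$ of the points $z_0$ in each generation. The source is uniformly integrable along the axis, so these points contribute little once $Z$ is very large. The use of a maximal function to control the logarithm of a displacement is borrowed from the work of Crippa and De Lellis \cite{cdl} on flows of Sobolev vector fields. The use of weights that move faster than the fluid is in the spirit of the local enstrophy estimates in \cite{tao}.

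\begin{remark}
Two of the four exponentials in Theorem \ref{main-1} come from the choice of $Z$. The third comes from the rate at which diffusion into the axis destroys swirl, and the fourth from the number of generations needed to make use of this rate. We do not expect the bound to be sharp.
\end{remark}

\begin{remark}
Our results are confined to axisymmetric flows. They do not improve the estimate of \cite{lm} for general solutions, and they do not exclude Type I blowup without symmetry. Nor do they settle the regularity problem for axisymmetric flows, since they leave open singularities at which the swirl grows faster than the Type I rate. The endpoint $q=3$ of Theorem \ref{main-3} is also not covered.
\end{remark}

\section{Notation}\label{notation-sec}

We write $X\lesssim Y$ or $X=O(Y)$ when $|X|\le CY$ for an absolute constant $C$, and indicate any further dependence by subscripts. Since $A$ may be increased, we assume throughout that it exceeds a large absolute constant. We write $\|\cdot\|_q$ for the $L^q(\R^3)$ norm, and $\langle x\rangle\coloneqq(1+|x|^2)^{1/2}$. The letter $D$ always ranges over $1,2,4,\dots$.

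Points of $\R^3$ are written $x=(x_h,z)$, with $r=|x_h|$, and similarly for $x'$. The distance between $x$ and $x'$ in the meridional half-plane is denoted by $\delta\coloneqq|(r,z)-(r',z')|$.

For an axisymmetric solution with vorticity $\omega=\nabla\times u$, we set
$$v\coloneqq u_re_r+u_ze_z,\quad\Gamma\coloneqq ru_\theta,\quad\Omega\coloneqq\frac{\omega_\theta}r,\quad J\coloneqq\frac{\omega_r}r=-\frac{\partial_zu_\theta}{r},\quad W\coloneqq\frac{u_r}r.$$
These are smooth on $\R^3$, $v$ is divergence-free, and $\Gamma=O(r^2)$ near the axis. As the data are Schwartz, $\Gamma,\Omega,J$ and their derivatives decay rapidly in space, uniformly on compact time intervals. This qualitative fact is used only to justify integrations by parts. We have the standard equations (see e.g. \cite{cfz})
\begin{align}
\partial_t\Gamma+v\cdot\nabla\Gamma&=\Delta\Gamma-\tfrac2r\partial_r\Gamma,\label{gam}\\
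\partial_t\Omega+v\cdot\nabla\Omega&=\Delta\Omega+\tfrac2r\partial_r\Omega+S,\label{om}\\
\partial_tJ+v\cdot\nabla J&=\Delta J+\tfrac2r\partial_rJ+(\nabla\times(u_\theta e_\theta))\cdot\nabla W,\label{jay}
\end{align}
where the source $S$ is given by
$$S\coloneqq\frac{\partial_z(\Gamma^2)}{r^4}=-\frac{2u_\theta J}r.$$
Under \eqref{data}, the maximum principle for \eqref{gam} gives $|\Gamma|\le A$, and at time $-1$ we have $|\Omega|+|J|\lesssim A\langle x\rangle^{-5}$ and $|\Gamma|\le A\min(1,r)$.

We use the following known consequences of the Biot-Savart law:
\begin{equation}\label{bs}
|v(x)|\lesssim\int\frac{r'|\Omega(x')|}{|x-x'|^2}\,dx',\qquad|W(x)|\lesssim\int\frac{|\Omega(x')|}{|x-x'|^2}\,dx',
\end{equation}
\begin{equation}\label{bs2}
\|\nabla W\|_2\lesssim\|\Omega\|_2,\qquad\|\nabla^2W\|_2\lesssim\|\nabla\Omega\|_2.
\end{equation}
The first bound in \eqref{bs} is immediate. For the second see \cite{sy}, \cite{ahk}, and for \eqref{bs2} see \cite{cfz}, \cite{lz}.

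We also use the classical theory of bounded solutions \cite{leray}, \cite{knss}. The kernel of $e^{s\Delta}\mathbb P\nabla\cdot$ is $O((s^{1/2}+|x|)^{-4})$, where $\mathbb P$ is the Leray projection. There is an absolute $c>0$ such that if $\|u(t_0)\|_\infty\le M$, then the solution persists with $\|u\|_\infty\le2M$ on $[t_0,t_0+cM^{-2}]$, and $\|\nabla u\|_\infty\lesssim M^2$ on the second half of this interval.

For a parameter $Z\ge4$, which is a power of four, we define
\begin{equation}\label{e-def}
w\coloneqq\Big(1+\frac rZ\Big)^{5/8},\qquad e\coloneqq|\Omega|^{5/4}+|t|\,\big|\nabla|\Omega|^{5/8}\big|^2.
\end{equation}
The speed of the flow as seen from a point $z_0$ of the axis, at distances $d$ and beyond, is measured by
\begin{equation}\label{mu-def}
\mu(t,z_0,d)\coloneqq\sup_{x\in\R^3}\frac{|v(t,x)|}{|x-z_0e_z|+d}.
\end{equation}
This is continuous, and non-increasing in $d$. Its time integral is invariant under rescaling.

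Writing $|x-x'|^2=\delta^2+2rr'(1-\cos\vartheta)$ and integrating in $\vartheta$, we find that the averages of $|x-x'|^{-2}$ and $\langle x-x'\rangle^{-2}$ over rotations of $x'$ about the axis are
\begin{equation}\label{avg}
O\Big(\frac1{\delta(\delta+r')}\Big)\quad\text{and}\quad O\Big(\frac1{\langle\delta\rangle(\langle\delta\rangle+r')}\Big)
\end{equation}
respectively. We estimate the second kernel as follows.

\begin{lemma}[Kernel estimate]\label{kernel}
For any $g\ge0$ and $x\in\R^3$, one has
$$\int\frac{\langle r'\rangle\,g(x')^{4/5}}{\langle\delta\rangle(\langle\delta\rangle+r')}\,dx'\lesssim\sum_D\frac{\min(r+D,Z)^{1/5}\min(1,Z/D)^{3/10}}{D^{3/5}}\Big(\int_{|z'-z|\le D}gw\,dx'\Big)^{4/5}.$$
\end{lemma}

\begin{proof}
Apply H\"older's inequality on each region $D/2<\langle\delta\rangle\le D$. This region has area $O(D^2)$ in the variables $(r',z')$, so the factor not involving $g$ is at most a constant times the fifth root of
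$$D^{-3}\sup_{r'\le r+D}\frac{\langle r'\rangle^6}{(D+r')^5}\Big(1+\frac{r'}Z\Big)^{-5/2}.$$
The supremum is $O(r+D)$, it is $O(Z)$, and it is also $O(Z^{5/2}D^{-3/2})$. The claim follows.
\end{proof}

\section{Basic estimates}

In this section we work within one generation, rescaled to unit size, and record what a bound on the density of $e$ implies.

\begin{proposition}[Estimates in one generation]\label{basic}
Let $u$ be a classical axisymmetric solution on $I\times\R^3$, where $I=[-1,t_1]$ and $t_1\le-1/4$. Suppose that $|\Gamma|\le2A\min(1,r)$, and that for some $K\ge1$ one has
\begin{equation}\label{hyp}
\int_I\int_{|z-z_1|\le Z}ew\,dx\,dt\le KZ\quad\text{for all }z_1\in\R.
\end{equation}
Then the following hold for all $z_1\in\R$.
\begin{itemize}
\item[(i)] (Speed at large distances) For $d\ge Z$,
$$\int_I\mu(t,z_1,d)\,dt\lesssim K^{4/5}(Z/d)^{1/10}.$$
\item[(ii)] (Typical speed at intermediate distances) We have
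$$\int_{|z_0-z_1|\le Z}\int_I\mu(t,z_0,Z^{1/2})\,dt\,dz_0\lesssim K^{4/5}Z.$$
\item[(iii)] (Radial strain) We have
$$\int_I\sup_{x_h}\int_{|z-z_1|\le2Z}|W(t,x_h,z)|\,dz\,dt\lesssim K^{4/5}Z.$$
\item[(iv)] (Dissipation of swirl) For $3<a<4$, let $G_a\coloneqq r^{-a}(|\nabla\Gamma|^2+r^{-2}\Gamma^2)$. Then
$$\int_I\int_{|z-z_1|\le Z}G_a\,dx\,dt\lesssim_aA^2K^{4/5}Z.$$
\item[(v)] (Uniform integrability of the source) For measurable $F\subset[z_1-Z,z_1+Z]$,
$$\int_I\int_{z\in F}|S|^{5/4}(1+r^2)\,dx\,dt\lesssim A^{5/2}K^{4/5}Z\Big(\frac{|F|}Z\Big)^{1/26}.$$
\item[(vi)] (From vorticity to velocity) Suppose that at some time $t\in I$ one has $\int_{|z-z_0|\le Z}|\Omega|^{5/4}w\,dx\le KZ$ for all $z_0$. Then, at that time,
$$\sup_{y\in\R^3}\|v\|_{L^{10/3}(B(y,1))}\lesssim KZ.$$
\end{itemize}
\end{proposition}

\begin{proof}
We often suppress the time variable. Define
$$\bar e(y)\coloneqq\int_{B(y,1)}e\,dx,\qquad E(z_0,D)\coloneqq\frac1D\int_{|z-z_0|\le D}ew\,dx.$$
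The function $\bar e$ is axisymmetric, and $\int_{|z-z_0|\le D}\bar ew\,dx\lesssim DE(z_0,2D)$. By \eqref{hyp} and H\"older's inequality,
\begin{equation}\label{Eint}
\int_IE(z_0,D)^{4/5}\,dt\lesssim K^{4/5}\quad\text{for }D\ge Z.
\end{equation}
Sobolev embedding, applied to $|\Omega|^{5/8}$, gives $\|\Omega\|_{L^{15/4}(B(y,1))}\lesssim\bar e(y)^{4/5}$. The function $|x|^{-2}$ is locally in the dual space $L^{15/11}$. Writing the integrals in \eqref{bs} as averages of integrals over unit balls, we deduce that
\begin{equation}\label{bs3}
|v(x)|\lesssim\int\frac{\langle r'\rangle\,\bar e(x')^{4/5}}{\langle x-x'\rangle^2}\,dx',\qquad|W(x)|\lesssim\int\frac{\bar e(x')^{4/5}}{\langle x-x'\rangle^2}\,dx'.
\end{equation}

We begin with (i) and (ii). Let $d'\ge Z^{1/2}$ be a power of two, and let $|x-z_0e_z|\le d'$. We apply \eqref{avg} and Lemma \ref{kernel} to the first bound in \eqref{bs3}, and treat the terms $D\le d'$ and $D>d'$ separately. This gives
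$$\frac{|v(x)|}{d'}\lesssim\min\Big(1,\frac Z{d'}\Big)^{1/5}E(z_0,4d')^{4/5}+\frac1{d'}\sum_{D>d'}D^{2/5}\min\Big(1,\frac ZD\Big)^{1/2}E(z_0,4D)^{4/5}.$$
Since $d'\ge Z^{1/2}$, the coefficients in the sum add up to $O(1)$ over $D\le Z$, and are at most $(Z/D)^{1/10}$ for $D\ge Z$. Hence for $d\ge Z^{1/2}$ we have
$$\mu(t,z_0,d)\lesssim1_{d<Z}\sup_{D\le Z}E(z_0,D)^{4/5}+\sum_{D\ge\max(d,Z)}(Z/D)^{1/10}E(z_0,D)^{4/5}.$$
Now (i) follows from \eqref{Eint}.

For $|z_0-z_1|\le Z$, the quantity $\sup_{D\le Z}E(z_0,D)$ is bounded by a constant times the Hardy-Littlewood maximal function of $z\mapsto1_{|z-z_1|\le2Z}\int ew\,dx_h$. The weak type $(1,1)$ inequality and the layer cake formula give
$$\int_{|z_0-z_1|\le Z}\sup_{D\le Z}E(z_0,D)^{4/5}\,dz_0\lesssim Z^{1/5}\big(ZE(z_1,2Z)\big)^{4/5}.$$
Together with \eqref{Eint}, this proves (ii).

For (iii), we integrate the second bound in \eqref{bs3} over $|z-z_1|\le2Z$. When $|z'-z_1|\le4Z$, the integrated kernel is $O(\langle x_h-x_h'\rangle^{-1})$. By H\"older's inequality this region contributes
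$$\lesssim(ZE(z_1,8Z))^{4/5}\,Z^{1/5}.$$
When $D<|z'-z_1|\le2D$ with $D\ge4Z$, the integrated kernel is $O(Z(D+|x_h-x_h'|)^{-2})$. This region contributes
$$\lesssim Z\,(DE(z_1,4D))^{4/5}D^{-7/5}=ZD^{-3/5}E(z_1,4D)^{4/5}.$$
Both bounds are uniform in $x_h$. Summing in $D$ and using \eqref{Eint}, we obtain (iii).

Now we prove (iv), which is a localised version of a weighted estimate of the type used in \cite{np}. Let $\chi(z)\ge0$ be a cutoff which equals $1$ for $|z-z_1|\le Z$, vanishes for $|z-z_1|\ge2Z$, and has $\chi^{(j)}=O(Z^{-j})$ for $j\le2$. We multiply \eqref{gam} by $\Gamma r^{-a}\chi$ and integrate. As $\Gamma=O(r^2)$ and $a<4$, there are no boundary terms on the axis, and
$$\int_0^\infty\Gamma\Big(\partial_r^2\Gamma-\frac{\partial_r\Gamma}r\Big)r^{1-a}\,dr=-\int_0^\infty|\partial_r\Gamma|^2r^{1-a}\,dr+\frac{a(a-2)}2\int_0^\infty\Gamma^2r^{-1-a}\,dr.$$
By Hardy's inequality
$$\int_0^\infty\Gamma^2r^{-1-a}\,dr\le\frac4{a^2}\int_0^\infty|\partial_r\Gamma|^2r^{1-a}\,dr,$$
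the right-hand side of the previous identity is at most $-\frac{4-a}a\int_0^\infty|\partial_r\Gamma|^2r^{1-a}\,dr$. Hence, for some $c_a>0$,
$$\partial_t\int\Gamma^2r^{-a}\chi\,dx+c_a\int G_a\chi\,dx\lesssim\int_{|z-z_1|\le2Z}\Gamma^2r^{-a}\Big(|W|+\frac{|v|}Z+\frac1{Z^2}\Big)\,dx.$$
We have $\Gamma^2r^{-a}\lesssim A^2\rho(r)$, where $\rho(r)\coloneqq\min(r^{2-a},r^{-a})$. Since $3<a<4$, the function $(1+r)\rho(r)$ is integrable in $x_h$. On the region of integration we also have $|v|/Z\lesssim(1+r)\mu(t,z_1,Z)$. Finally, $\int\Gamma^2r^{-a}\chi\,dx\lesssim_aA^2Z$ at the initial time. Integrating over $I$ and using (i) and (iii), we obtain (iv).

For (v), we start from $|S|^{5/4}\lesssim|\Gamma|^{5/4}|\nabla\Gamma|^{5/4}r^{-5}$. In the region $r\le1$ we take $a\coloneqq\frac{39}{10}$ and $b\coloneqq\frac38-\frac1{26}$. Then
$$|S|^{5/4}\lesssim\big(r^{-a}|\nabla\Gamma|^2\big)^{5/8}\big(r^{-a-2}\Gamma^2\big)^b\Big(\frac{|\Gamma|}r\Big)^{\frac54-2b}r^{\frac{25}{26}a-\frac{15}4}\lesssim A^{\frac54-2b}\,G_a^{25/26},$$
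because the last power of $r$ has exponent zero. By H\"older's inequality and (iv), this region contributes
$$\lesssim A^{\frac54-2b}\big(A^2K^{4/5}Z\big)^{25/26}|F|^{1/26},$$
which is acceptable. In the region $r\ge1$ we take $a\coloneqq\frac{16}5$, so that
$$|S|^{5/4}(1+r^2)\lesssim A^{5/4}G_a^{5/8}r^{-1}.$$
As $r^{-8/3}$ is integrable in $x_h$ on this region, the contribution is
$$\lesssim A^{5/4}\big(A^2K^{4/5}Z\big)^{5/8}|F|^{3/8},$$
which is also acceptable.

Finally we prove (vi). By \eqref{bs} and \eqref{avg},
$$|v(x)|\lesssim\int\frac{r'|\Omega(x')|}{\delta(\delta+r')}\,dx'.$$
By Lemma \ref{kernel} with $g=|\Omega|^{5/4}$, the region $\delta\ge1$ contributes
$$\lesssim\sum_DD^{-3/5}Z^{1/5}\min(1,Z/D)^{3/10}\big(K\max(D,Z)\big)^{4/5}\lesssim KZ.$$
The region $\delta\le1$ contributes $O(\int_{\delta\le1}\delta^{-1}r'|\Omega|\,dr'dz')$. Since $r^{1/4}\le Z^{1/4}w$, the function $r\Omega$ has norm $O(KZ)$ in $L^{5/4}(dr\,dz)$ on any strip $|z-z_0|\le2$. By the Hardy-Littlewood-Sobolev inequality in the plane, this last contribution has norm $O(KZ)$ in $L^{10/3}(dr\,dz)$ on any unit disc. A circle about the axis meets $B(y,1)$ in an arc of length $O(1)$, so the same bound holds in $L^{10/3}(B(y,1))$.
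\end{proof}

\section{A duality inequality for the vorticity}

We now control the transport of vorticity between generations. In this section $u$ is a classical axisymmetric solution on $[-1,t_1]\times\R^3$, with $t_1<0$.

By a \emph{supersolution} we mean an axisymmetric function $\varphi$ on this region, $C^1$ in time and smooth in space, such that
\begin{equation}\label{super}
\partial_t\varphi+v\cdot\nabla\varphi+\Delta\varphi-\tfrac2r\partial_r\varphi\le0.
\end{equation}
We also require that $\varphi$ is bounded below by a positive constant, and that $\varphi$ and its derivatives grow at most polynomially in space.

\begin{lemma}[Duality inequality]\label{dual}
If $\varphi$ is the infimum of countably many supersolutions, then
\begin{align*}
&\sup_{-1\le t\le t_1}|t|^{1/32}\int|\Omega|^{5/4}\varphi\,dx+\int_{-1}^{t_1}\int|t|^{-31/32}e\varphi\,dx\,dt\\
&\qquad\lesssim\int|\Omega|^{5/4}\varphi(-1,x)\,dx+\int_{-1}^{t_1}\int|t|^{9/32}|S|^{5/4}\varphi\,dx\,dt,
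\end{align*}
where the first integral on the right is taken at time $-1$.
\end{lemma}

\begin{proof}
First let $\varphi$ be a single supersolution, and put $f\coloneqq|\Omega|^{5/4}$. From \eqref{om} and the chain rule we have
$$\partial_tf+v\cdot\nabla f-\Delta f-\tfrac2r\partial_rf+\tfrac45\big|\nabla|\Omega|^{5/8}\big|^2\le\tfrac54|\Omega|^{1/4}|S|.$$
To be precise, one carries out the computation below with $f$ replaced by $(\Omega^2+\eta^2)^{5/8}-\eta^{5/4}$, and then lets $\eta\to0$ using Fatou's lemma. By Young's inequality, the right-hand side is at most $\frac{f}{64|t|}+O(|t|^{1/4}|S|^{5/4})$.

We multiply by $|t|^{1/32}\varphi$ and integrate by parts. The term on the axis has a favourable sign, because
$$\int\varphi\,\tfrac2r\partial_rf\,dx=-\int f\,\tfrac2r\partial_r\varphi\,dx-4\pi\int_\R(\varphi f)|_{r=0}\,dz.$$
Using \eqref{super}, we arrive at
$$\partial_t\Big(|t|^{1/32}\int f\varphi\,dx\Big)+\frac1{64}|t|^{-31/32}\int e\varphi\,dx\lesssim|t|^{9/32}\int|S|^{5/4}\varphi\,dx,$$
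in the sense of an upper bound for the left-hand side. Integrating in time gives the claim.

If $\varphi_1,\dots,\varphi_n$ are supersolutions and $m\ge1$, then $(\sum_i\varphi_i^{-m})^{-1/m}$ is a concave function of the $\varphi_i$ which is increasing in each of them. It is therefore again a supersolution. Letting $m\to\infty$ and then $n\to\infty$, we obtain the general case by dominated convergence.
\end{proof}

The freedom to take an infimum is important, as it lets us use a different supersolution for each point at which vorticity is created. The ones we need are explicit.

\begin{lemma}[Expanding weights]\label{weights}
For $z_0\in\R$ and $d>0$, the function
$$P_{z_0,d}(t,x)\coloneqq\exp\Big(\int_t^{t_1}\Big(4\mu(s,z_0,d)+\frac2{d^2}\Big)\,ds\Big)\big(|x-z_0e_z|^2+d^2\big)$$
is a supersolution.
\end{lemma}

\begin{proof}
Write $y\coloneqq x-z_0e_z$. By \eqref{mu-def},
$$v\cdot\nabla|y|^2\le2\mu|y|(|y|+d)\le4\mu(|y|^2+d^2).$$
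Also $(\Delta-\frac2r\partial_r)|y|^2=2\le\frac2{d^2}(|y|^2+d^2)$. These two terms are cancelled by the time derivative of the exponential.
\end{proof}

\section{Main estimate}

We can now show that a Type I bound on the swirl forces a Type I bound on the whole velocity.

\begin{theorem}[Main estimate]\label{main-est}
Under the hypotheses of Theorem \ref{main-1}, with $A$ sufficiently large, one has
$$\|u(t)\|_\infty\le\exp\exp(A^{15})\,|t|^{-1/2}\quad\text{for }-1\le t\le t_*.$$
\end{theorem}

\begin{proof}
Set $K\coloneqq A^{13}$, and let $Z$ be the least power of four exceeding $\exp\exp(A^{14})$. For $k\ge0$, let $\lambda_k\coloneqq2^{-k}$ and
$$I_k\coloneqq[-\lambda_k^2,-\lambda_k^2/4]\cap[-1,t_*],\qquad u^{(k)}(t,x)\coloneqq\lambda_ku(\lambda_k^2t,\lambda_kx).$$
We consider only those $k$ for which $I_k$ is non-empty. Quantities associated with $u^{(k)}$ carry the superscript $(k)$, and are considered on the interval $I^{(k)}\coloneqq\lambda_k^{-2}I_k$. By \eqref{type1} and the maximum principle, $|\Gamma^{(k)}|\le2A\min(1,r)$ there.

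We claim that for all $k$ and $z_1$,
\begin{equation}\label{goal}
\sup_{t\in I^{(k)}}\int_{|z-z_1|\le Z}|\Omega^{(k)}|^{5/4}w\,dx+\int_{I^{(k)}}\int_{|z-z_1|\le Z}e^{(k)}w\,dx\,dt\le\frac{KZ}2.
\end{equation}
By Lemmas \ref{dual} and \ref{weights}, the function $e\,(1+r^2)$ is integrable on $[-1,t_*]\times\R^3$. So the supremum over $k$ and $z_1$ of the second term in \eqref{goal} depends continuously on $t_*$, and vanishes when $t_*=-1$. By a continuity argument, it suffices to prove \eqref{goal} under the assumption that every $u^{(k)}$ obeys \eqref{hyp}. Proposition \ref{basic} is then available in every generation.

Fix $k$, and let $t_1$ be the right endpoint of $I_k$. After a translation along the axis we may take $z_1=0$; the only property of the data used in proving \eqref{goal} is the translation-invariant bound
\begin{equation}\label{init}
\int|\Omega(-1,x)|^{5/4}(1+r^2)\,dx\lesssim A^{5/4}.
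\end{equation}
In the original variables, the weight in \eqref{goal} is
$$\chi_k(x)\coloneqq\Big(1+\frac r{Z\lambda_k}\Big)^{5/8}1_{|z|\le Z\lambda_k}.$$
For $0\le j\le k$ we have $\chi_k\le2^{\frac58(k-j)}\chi_j$. On the support of $\chi_j$, both $1+\frac r{Z\lambda_j}$ and $\langle\frac{z_0}{Z\lambda_j}\rangle$ are $O(1+\frac{|x-z_0e_z|}{Z\lambda_j})$, for any $z_0$. As $\frac58+\frac{11}8=2$, it follows that the supersolutions
$$\varphi_{j,z_0,d}\coloneqq2^{\frac58(k-j)}\Big\langle\frac{z_0}{Z\lambda_j}\Big\rangle^{-11/8}\Big(1+\frac{P_{z_0,d}}{(Z\lambda_j)^2}\Big)$$
all satisfy $\varphi_{j,z_0,d}\gtrsim\chi_k$ on $[-1,t_1]\times\R^3$. Let $\varphi$ be their infimum over $0\le j\le k$, $z_0\in\R$ and $d\in\{Z\lambda_j,Z^{1/2}\lambda_j\}$. By continuity in $z_0$, this equals a countable infimum, so Lemma \ref{dual} applies.

On rescaling the generation $I_j$ to unit size, each term in Lemma \ref{dual} acquires a factor $\lambda_j^{-11/16}$. Write $\varphi^{(j)}(t,x)\coloneqq\varphi(\lambda_j^2t,\lambda_jx)$, and let $L$ denote the left-hand side of \eqref{goal}. Then
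\begin{equation}\label{Lsum}
\begin{split}
L\lesssim{}&2^{-\frac{11}{16}k}\int|\Omega(-1,x)|^{5/4}\varphi(-1,x)\,dx\\
&+\sum_{j=0}^k2^{-\frac{11}{16}(k-j)}\int_{I^{(j)}}\int|S^{(j)}|^{5/4}\varphi^{(j)}\,dx\,dt.
\end{split}
\end{equation}

We bound $\varphi^{(j)}(t,x)$, for $t\in I^{(j)}$, in two ways. In both we choose $z_0$ to be the height $\lambda_jz$ of the point in question.

First take $d=Z\lambda_j$. In the units of a generation $i\ge j$, this distance equals $2^{i-j}Z$. So Proposition \ref{basic}(i) gives
$$\int_{-\lambda_j^2}^{t_1}\mu(s,z_0,Z\lambda_j)\,ds\lesssim\sum_{i\ge j}K^{4/5}2^{-(i-j)/10}\lesssim K.$$
Hence at every point we have
\begin{equation}\label{crude}
\varphi^{(j)}(t,x)\lesssim2^{\frac58(k-j)}\langle z/Z\rangle^{-11/8}\exp(O(K))\,(1+r^2).
\end{equation}

Next take $d=Z^{1/2}\lambda_j$, and define the exceptional set
$$F_j\coloneqq\Big\{z\in\R:\ \int_{-\lambda_j^2}^{t_1}\mu(s,\lambda_jz,Z^{1/2}\lambda_j)\,ds>\frac14\log Z\Big\}.$$
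For $z\notin F_j$, the exponential factor in $P_{z_0,d}$ is $O(Z)$. Since $Z(r^2+Z)/Z^2\le1+r^2$, we obtain the better bound
\begin{equation}\label{fine}
\varphi^{(j)}(t,x)\lesssim2^{\frac58(k-j)}\langle z/Z\rangle^{-11/8}(1+r^2)\quad\text{for }z\notin F_j.
\end{equation}

We now estimate the size of $F_j$. Let $H$ be an interval of length $2Z$. In the units of a generation $i$ with $j\le i\le k$, the interval $\lambda_jH$ is a union of $2^{i-j}$ intervals of length $2Z$, and $d$ is at least $Z^{1/2}$. By Proposition \ref{basic}(ii), the average of $\int_{I_i}\mu(s,\lambda_jz,d)\,ds$ over $z\in H$ is therefore $O(K)$. Summing over $i$ and applying Markov's inequality, we get
\begin{equation}\label{rare}
\frac{|F_j\cap H|}Z\lesssim\frac{(k-j+1)K}{\log Z}.
\end{equation}

Partition the axis into such intervals $H$. On each of them we apply Proposition \ref{basic}(v) twice: to $H\setminus F_j$, using \eqref{fine}, and to $H\cap F_j$, using \eqref{crude} and \eqref{rare}. The factors $\langle z/Z\rangle^{-11/8}$ are summable over the intervals. So the $j^{\rm th}$ summand in \eqref{Lsum} is
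$$\lesssim2^{-(k-j)/16}A^{5/2}K^{4/5}Z\Big(1+\exp(O(K))\Big(\frac{(k-j+1)K}{\log Z}\Big)^{1/26}\Big).$$
By \eqref{init} and \eqref{crude}, the first term in \eqref{Lsum} is at most $\exp(O(K))$. Since $\log Z\ge\exp(A^{14})$ and $K=A^{13}$, we may sum in $j$ to conclude that
$$L\lesssim A^{5/2}K^{4/5}Z=A^{-1/10}KZ.$$
As $A$ is large, this proves \eqref{goal}.

It remains to convert \eqref{goal} into a pointwise bound. Let
$$N\coloneqq\sup_{-1\le t\le t_*}|t|^{1/2}\|u(t)\|_\infty,$$
which is finite. Fix a time $t$, and rescale so that it becomes $-1$. By \eqref{goal}, Proposition \ref{basic}(vi) and \eqref{type1}, the rescaled solution obeys
$$\sup_y\|u(s)\|_{L^{10/3}(B(y,1))}\lesssim KZ,\qquad\|u(s)\|_\infty\le N$$
for all $s\in[-2,-1]$ at which it is defined. For $0<s\le1$, the operators $e^{s\Delta}$ and $e^{s\Delta}\mathbb P\nabla\cdot$ map this uniformly local $L^{10/3}$ space to $L^\infty$, with norms $O(s^{-9/20})$ and $O(s^{-19/20})$ respectively. Let $0<h\le1$. We apply Duhamel's formula starting from time $-1-h$, or from the initial time if that is later; in the latter case we use \eqref{data} for the linear term. Taking the supremum over $t$, we obtain
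$$N\lesssim A+h^{-9/20}KZ+h^{1/20}KZN.$$
Choosing $h$ to be a small multiple of $(KZ)^{-20}$ gives $N\lesssim(KZ)^{10}$, and the theorem follows.
\end{proof}

\section{Applications}\label{final-sec}

We now prove the theorems stated in the introduction. We will need the energy estimates of \cite{cfz} for $\Omega$ and $J$. Multiply \eqref{om} and \eqref{jay} by $\Omega$ and $J$ respectively, discard the favourable terms on the axis, and integrate the curl by parts. This gives
\begin{align}
\tfrac12\partial_t\|\Omega\|_2^2+\|\nabla\Omega\|_2^2&\le\int\Omega S\,dx,\label{en1}\\
\tfrac12\partial_t\|J\|_2^2+\|\nabla J\|_2^2&\le\|\nabla J\|_2\|u_\theta\nabla W\|_2.\label{en2}
\end{align}

We begin with Theorem \ref{main-1}. Put $N\coloneqq\exp\exp(A^{15})$ and $\nu\coloneqq\exp(-16N^2)$. The first step is to show that the swirl is in fact subcritical. This uses only the lower bound $u_r\ge-N|t|^{-1/2}$ from Theorem \ref{main-est}, and is a quantitative form of the principle in \cite{zhang}. Define
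$$\Phi(y)\coloneqq1-\exp(-2Ny)+\nu y,\qquad g(t,x)\coloneqq|t|^\nu\Phi(r/|t|^{1/2}).$$
Writing $y=r/|t|^{1/2}$ and using $\Phi'\ge0$, we compute for $r>0$ that
\begin{align*}
|t|^{1-\nu}\big(\partial_t+v\cdot\nabla-\Delta+\tfrac2r\partial_r\big)g&\ge-\Phi''+\Big(\frac y2-N\Big)\Phi'-\nu\Phi\\
&\ge2N^2\exp(-2Ny)+\nu\Big(\frac y4-N-1\Big).
\end{align*}
This is non-negative: for $y\ge8N$ both terms are non-negative, and for $y\le8N$ the first term is at least $2N^2\nu$. We have $|\Gamma|\le2Ag$ at time $-1$ and on the axis, and $\Gamma$ decays at spatial infinity. By the maximum principle for \eqref{gam}, $|\Gamma|\le2Ag$ everywhere. Since $\Phi(y)\le3Ny$, we conclude that
\begin{equation}\label{sub}
\|u_\theta(t)\|_\infty\le6AN|t|^{\nu-\frac12}.
\end{equation}
In particular, $\int_{-1}^{t_*}\|u_\theta(t)\|_\infty^2\,dt\lesssim A^2N^2/\nu$.

Next we bound the meridional flow. Integration by parts in $r$ gives $\int f^2r^{-1}\,dx\le2\|f\|_2\|\nabla f\|_2$. We apply this to $\Omega$ and $J$ in \eqref{en1}, recalling that $S=-2u_\theta J/r$, and we use \eqref{bs2} in \eqref{en2}. By Young's inequality,
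$$\partial_t\big(\|\Omega\|_2^2+\|J\|_2^2\big)\le O\big(\|u_\theta\|_\infty^2\big)\big(\|\Omega\|_2^2+\|J\|_2^2\big).$$
Gronwall's inequality then gives $\|\Omega(t)\|_2\le X\coloneqq\exp(\nu^{-2})$ for all $t$.

The energy identity for $\omega_\theta=r\Omega$ reads
$$\tfrac12\partial_t\|\omega_\theta\|_2^2+\|\nabla(\omega_\theta e_\theta)\|_2^2=\int u_r\Omega\,\omega_\theta\,dx+2\int u_\theta(\partial_zu_\theta)\Omega\,dx.$$
As $\|v\|_6\lesssim\|\omega_\theta\|_2$, the right-hand side is
$$\lesssim X\|\omega_\theta\|_2^{3/2}\|\nabla(\omega_\theta e_\theta)\|_2^{1/2}+X\|u_\theta\|_\infty\|\nabla u\|_2.$$
The usual energy inequality gives $\int\|\nabla u\|_2^2\,dt\lesssim A^2$. Applying Young's inequality and integrating in time, we find that
$$\|v(t)\|_6\lesssim\|\omega_\theta(t)\|_2\le X^{O(1)}.$$

By Theorem \ref{main-est} and the theory of bounded solutions, we have $\|\nabla u(t)\|_\infty\lesssim N^2|t|^{-1}$ for $t\ge-1/2$. The same bound holds for $\nabla v$, since $v$ is the average of $u$ and its reflection in a plane containing the axis. From \eqref{sub} and the Gagliardo-Nirenberg inequality $\|v\|_\infty\lesssim\|v\|_6^{2/3}\|\nabla v\|_\infty^{1/3}$, we get
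$$|t|^{1/2}\|u(t)\|_\infty\le X^{O(1)}|t|^{1/6}+6AN|t|^\nu\quad\text{for }-1/2\le t\le t_*.$$
At the time $t_2\coloneqq-\exp(-\nu^{-3})$, the right-hand side is smaller than any prescribed absolute constant, provided $A$ is large. If $t_*>t_2$, the local theory thus gives $\|u(t)\|_\infty\le|t_2|^{-1/2}$ for $t_2\le t\le t_*$. For $t\le\min(t_2,t_*)$ we have $\|u(t)\|_\infty\le N|t_2|^{-1/2}$ by Theorem \ref{main-est}. Since
$$N|t_2|^{-1/2}\le\exp\exp\exp\exp(A^{O(1)}),$$
Theorem \ref{main-1} follows.

Now we prove Theorem \ref{main-2}. After rescaling and translating in time, we may assume that the solution starts at time $-1$ and blows up at time $0$. If the conclusion fails, then for $t_*$ close to $0$ the hypotheses \eqref{data} and \eqref{type1} hold on $[-1,t_*]$ with
$$A=M\Big(\log\log\log\log\frac1{|t_*|}\Big)^c,$$
where $M$ does not depend on $t_*$. If $c$ is small enough, Theorem \ref{main-1} gives $\|u(t_*)\|_\infty\le|t_*|^{-1/4}$ for all $t_*$ sufficiently close to $0$. The local theory then continues the solution past time $0$, a contradiction.

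Finally we prove Theorem \ref{main-3}. The case $q=\infty$ is contained in Theorem \ref{main-2}, so let $3<q<\infty$. We allow implied constants to depend on $q$. Normalise as before, and suppose for contradiction that for some large $A$ we have \eqref{data} and
\begin{equation}\label{lq}
\|u_\theta(t)\|_q\le A|t|^{-\frac12+\frac3{2q}}\quad\text{for }-1\le t<0.
\end{equation}
We will deduce a Type I bound for $u_\theta$ in $L^\infty$. Let $c_0>0$ be a small constant, and put
$$\beta\coloneqq c_0A^{-2},\qquad Y\coloneqq\|\Omega\|_2^2+\beta\|J\|_2^2.$$
We claim that
\begin{equation}\label{Yineq}
\partial_tY+\|\nabla\Omega\|_2^2\le\frac Y{2|t|}+A^{O(1)}|t|^{-5/2}.
\end{equation}
Both this inequality and the bounds \eqref{lq} and $|\Gamma|\le A$ are scale-invariant, so it suffices to check \eqref{Yineq} when $|t|=1$.

By H\"older's inequality, Sobolev embedding and \eqref{bs2}, we have $\|u_\theta\nabla W\|_2\lesssim A(\|\Omega\|_2+\|\nabla\Omega\|_2)$. So \eqref{en2} gives
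\begin{equation}\label{Jpart}
\beta\partial_t\|J\|_2^2+\beta\|\nabla J\|_2^2\le O(c_0)\big(\|\Omega\|_2^2+\|\nabla\Omega\|_2^2\big).
\end{equation}

To estimate the right-hand side of \eqref{en1}, let $0<\eta,\epsilon<1$ be parameters. In the region $r\le\eta$ we use the Hardy-Sobolev inequality
$$\|r^{-s}f\|_m\lesssim_m\|\nabla f\|_2,\qquad2<m\le6,\quad s=\frac3m-\frac12$$
(see \cite{bt}), with $m=\frac{2q}{q-1}$. Here $2s-1=1-\frac3q$, so
$$\int_{r\le\eta}|\Omega S|\,dx\lesssim A\eta^{1-3/q}\|\nabla J\|_2\|\nabla\Omega\|_2.$$
In the region $r>\eta$ we set $h\coloneqq\max(|u_\theta|-\epsilon,0)^2$ and split
$$S=r^{-2}\partial_z(u_\theta^2-h)+r^{-2}\partial_zh.$$
The first term is at most $2\epsilon|J|/\eta$ in magnitude. For the second we integrate by parts in $z$. Since $|u_\theta|\le A/\eta$ in this region, and $h$ is supported on a set of measure at most $(A/\epsilon)^q$, we obtain
$$\int_{r>\eta}\Omega S\,dx\le\frac{2\epsilon}\eta\|J\|_2\|\Omega\|_2+\eta^{-2}\Big(\frac A\eta\Big)^2\Big(\frac A\epsilon\Big)^{q/2}\|\nabla\Omega\|_2.$$
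Choose $\eta$ and $\epsilon$ of size $A^{-O(1)}$ so that $A\eta^{1-3/q}$ and $\epsilon/\eta$ are both at most $c_0\beta^{1/2}$. Adding \eqref{Jpart} to twice \eqref{en1} and applying Young's inequality, we get \eqref{Yineq} when $c_0$ is small enough.

From \eqref{Yineq} and Gronwall's inequality,
$$Y(t)+\int_{-1}^t\|\nabla\Omega(s)\|_2^2\,ds\le A^{O(1)}|t|^{-3/2}.$$
By \eqref{bs2} and the Gagliardo-Nirenberg inequality, $\|W\|_\infty\lesssim\|\Omega\|_2^{1/2}\|\nabla\Omega\|_2^{1/2}$. Hence, with $t'\coloneqq\max(-1,2t)$,
$$\int_{t'}^t\|W(s)\|_\infty\,ds\le A^{O(1)}.$$
The swirl obeys the equation
$$\partial_tu_\theta+v\cdot\nabla u_\theta-\Delta u_\theta+r^{-2}u_\theta=-Wu_\theta.$$
So $|u_\theta|\exp(-\int_{t'}^t\|W\|_\infty\,ds)$ is a subsolution of $\partial_t+v\cdot\nabla-\Delta$. Since $v$ is divergence-free, Nash's estimate \cite{nash} shows that the evolution of this operator over a time $\tau$ maps $L^q$ to $L^\infty$ with norm $O(\tau^{-3/(2q)})$, independently of $v$. We use this and \eqref{lq} when $t\ge-1/2$, and the maximum principle and \eqref{data} when $t\le-1/2$. In either case
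$$\|u_\theta(t)\|_\infty\le\exp(A^{O(1)})|t|^{-1/2}.$$
This contradicts Theorem \ref{main-2}, and the proof of Theorem \ref{main-3} is complete.

\begin{thebibliography}{99}

\bibitem{ahk} H. Abidi, T. Hmidi, S. Keraani, \emph{On the global well-posedness for the axisymmetric Euler equations}, Math. Ann. \textbf{347} (2010).

\bibitem{bt} M. Badiale, G. Tarantello, \emph{A Sobolev-Hardy inequality with applications to a nonlinear elliptic equation arising in astrophysics}, Arch. Ration. Mech. Anal. \textbf{163} (2002).

\bibitem{csty} C.-C. Chen, R. M. Strain, T.-P. Tsai, H.-T. Yau, \emph{Lower bounds on the blow-up rate of the axisymmetric Navier-Stokes equations}, I: Int. Math. Res. Not. (2008); II: Comm. Partial Differential Equations \textbf{34} (2009).

\bibitem{cfz} H. Chen, D. Fang, T. Zhang, \emph{Regularity of 3D axisymmetric Navier-Stokes equations}, Discrete Contin. Dyn. Syst. \textbf{37} (2017).

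\bibitem{cdl} G. Crippa, C. De Lellis, \emph{Estimates and regularity results for the DiPerna-Lions flow}, J. Reine Angew. Math. \textbf{616} (2008).

\bibitem{ess} L. Escauriaza, G. Seregin, V. \v{S}ver\'ak, \emph{$L_{3,\infty}$-solutions of Navier-Stokes equations and backward uniqueness}, Russian Math. Surveys \textbf{58} (2003).

\bibitem{knss} G. Koch, N. Nadirashvili, G. Seregin, V. \v{S}ver\'ak, \emph{Liouville theorems for the Navier-Stokes equations and applications}, Acta Math. \textbf{203} (2009).

\bibitem{lady} O. A. Ladyzhenskaya, \emph{Unique global solvability of the three-dimensional Cauchy problem for the Navier-Stokes equations in the presence of axial symmetry}, Zap. Nauchn. Sem. LOMI \textbf{7} (1968).

\bibitem{lz} Z. Lei, Q. S. Zhang, \emph{Criticality of the axially symmetric Navier-Stokes equations}, Pacific J. Math. \textbf{289} (2017).

\bibitem{leray} J. Leray, \emph{Sur le mouvement d'un liquide visqueux emplissant l'espace}, Acta Math. \textbf{63} (1934).

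\bibitem{lm} Q. Liu, C. Meng, \emph{Double-exponential quantitative regularity for the three-dimensional Navier-Stokes equations}, arXiv:2612.50868.

\bibitem{nash} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. \textbf{80} (1958).

\bibitem{np} J. Neustupa, M. Pokorn\'y, \emph{Axisymmetric flow of Navier-Stokes fluid in the whole space with non-zero angular velocity component}, Math. Bohem. \textbf{126} (2001).

\bibitem{op} W. S. O\.za\'nski, S. Palasek, \emph{Quantitative control of solutions to the axisymmetric Navier-Stokes equations in terms of the weak $L^3$ norm}, Ann. PDE \textbf{9} (2023).

\bibitem{palasek} S. Palasek, \emph{Improved quantitative regularity for the Navier-Stokes equations in a scale of critical spaces}, Arch. Ration. Mech. Anal. \textbf{242} (2021).

\bibitem{ss} G. Seregin, V. \v{S}ver\'ak, \emph{On Type I singularities of the local axi-symmetric solutions of the Navier-Stokes equations}, Comm. Partial Differential Equations \textbf{34} (2009).

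\bibitem{sy} T. Shirota, T. Yanagisawa, \emph{Note on global existence for axially symmetric solutions of the Euler system}, Proc. Japan Acad. Ser. A \textbf{70} (1994).

\bibitem{tao} T. Tao, \emph{Quantitative bounds for critically bounded solutions to the Navier-Stokes equations}, arXiv:1908.04958.

\bibitem{uy} M. R. Ukhovskii, V. I. Yudovich, \emph{Axially symmetric flows of ideal and viscous fluids filling the whole space}, J. Appl. Math. Mech. \textbf{32} (1968).

\bibitem{wei} D. Wei, \emph{Regularity criterion to the axially symmetric Navier-Stokes equations}, J. Math. Anal. Appl. \textbf{435} (2016).

\bibitem{zhang} Q. S. Zhang, \emph{On partial type I solutions to the axially symmetric Navier-Stokes equations}, arXiv:2604.07785.

\end{thebibliography}

\end{document}
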